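# A log(2k−1) theorem for volume, and the rank of hyperbolic 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic 3-manifold with $k$-free fundamental group has at least the volume of a ball of radius $\frac12\log(2k-1)$, which is $\pi k-O(\log k)$. This holds even though the manifold need not contain such a ball. The proof works in every dimension and extends the $\log(2k-1)$ Theorem to $\mathbb H^n$. We also prove that every closed orientable hyperbolic 3-manifold satisfies $\operatorname{rank}\pi_1M\le 4.47\operatorname{vol}M+O(1)$ and $\dim H_1(M;\mathbb F_p)\le\min(4.47\operatorname{vol}M+59,\ 15\operatorname{vol}M)$.

## 1. Introduction

A group is *$k$-free* if all its subgroups of rank at most $k$ are free.

### Previous results

The $\log(2k-1)$ Theorem [CS1, ACCS, ACS] states that if $g_1,\dots,g_k$ freely generate a discrete subgroup of $\operatorname{Isom}_+\mathbb H^3$, then
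$$\sum_i \frac1{1+e^{d(o,g_io)}}\le\frac12\qquad\text{for all } o\in\mathbb H^3 .$$
Its proof uses the tameness and density theorems. It underlies a long program relating the volume of a closed orientable hyperbolic 3-manifold $M$ to its topology. The best results I know of are the following.

* If $\pi_1M$ is 4-free then $\operatorname{vol}M>3.57$, and if it is 5-free then $\operatorname{vol}M>3.77$ [GS2].
* If $\pi_1M$ is 2-free then $\operatorname{rank}\pi_1M<1+167.79\operatorname{vol}M$ [GS3]. For 5-free groups the coefficient is $157.497$ [GS4]. For $k$-free groups with $k$ large, this gives $\operatorname{vol}M>k/157.497$.
* For every prime $p$, $\dim H_1(M;\mathbb F_p)<168.602\operatorname{vol}M$ [GS3], improving the coefficient $334.08$ of [ALM]. Under extra hypotheses the coefficient is $157.763$ [GS4].

In [GS1, §1], Guzman and Shalen state two goals for this program. One is a volume bound for $k$-free manifolds that is linear in $k$, with a constant of order 1. The other is to improve the coefficient $334.08$ by a couple of orders of magnitude. We achieve the first, and asymptotically improve that coefficient by a factor of more than 74.

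### New results

Let $V_n(r)$ be the volume of a ball of radius $r$ in $\mathbb H^n$. Put
$$q_n(t)=\frac{\int_t^\infty\cosh^{1-n}s\,ds}{\int_0^\infty\cosh^{1-n}s\,ds},\qquad\text{so that}\qquad q_3(t)=\frac2{1+e^{2t}}.$$
Define $r_{n,k}$ by $q_n(r_{n,k})=1/k$. Thus $r_{3,k}=\frac12\log(2k-1)$.

**Theorem A.** *Let $n\ge3$ and $k\ge2$. A complete hyperbolic $n$-manifold $M$ with $k$-free fundamental group satisfies $\operatorname{vol}M\ge V_n(r_{n,k})$. For $n=3$ this reads*
$$\operatorname{vol}M\ \ge\ \pi\left(\frac{2k(k-1)}{2k-1}-\log(2k-1)\right).$$

In dimension 3 this improves the known bounds for every $k\ge4$:

| $k$ | 4 | 5 | 6 | large |
|---|---|---|---|---|
| previous bound | 3.57 | 3.77 | 3.77 | $k/157.497$ |
| Theorem A | 4.65 | 7.05 | 9.60 | $\pi k-O(\log k)$ |

It also improves both homology theorems of [GS2], whose thresholds are $3.69$ and $3.77$.

**Corollary.** *Let $M$ be a closed orientable hyperbolic 3-manifold. If $\operatorname{vol}M\le4.65$ then $\dim H_1(M;\mathbb F_2)\le7$. If $\operatorname{vol}M\le6.45$ then $\dim H_1(M;\mathbb F_2)\le10$.*

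**Theorem B.** *Let $M$ be a closed orientable hyperbolic 3-manifold.*

1. *If $\pi_1M$ is 2-free, then $\operatorname{rank}\pi_1M\le\min(4.47\operatorname{vol}M+59,\ 15\operatorname{vol}M)$.*
2. *With no hypothesis on $\pi_1M$, $\operatorname{rank}\pi_1M\le4.47\operatorname{vol}M+K$ for an absolute constant $K$.*
3. *With no hypothesis on $\pi_1M$, for every prime $p$,*
$$\dim H_1(M;\mathbb F_p)\le\min(4.47\operatorname{vol}M+59,\ 15\operatorname{vol}M).$$

*Part 3 also holds for noncompact orientable $M$ of finite volume, with coefficients $5.47$ and $16$.*

The constant $K$ is not explicit, and I do not claim that the coefficients are optimal. The Weeks manifold with $p=5$ shows that $15$ cannot be lowered below $2.12$ in part 3.

**Theorem C.** *Let $n\ge2$. If $g_1,\dots,g_k$ freely generate a discrete subgroup of $\operatorname{Isom}\mathbb H^n$, then for every $o\in\mathbb H^n$,*
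$$\sum_{i=1}^k q_n\big(\tfrac12 d(o,g_io)\big)\le1 .$$
*In each dimension, $1$ is the smallest constant valid for all $k$.*

For $n=3$ this is the $\log(2k-1)$ Theorem, now with an elementary proof. The case $n=2$ is in [He]. For $n\ge4$, the inequality of Hou and Balacheff–Merlin [BM] gives in general only $\max_i d(o,g_io)\ge\log(2k-1)/(n-1)$. Theorem C doubles the coefficient of $\log k$, and for fixed $k$ it has order $n^{-1/2}$ in place of $n^{-1}$.

Earlier volume bounds for $k$-free manifolds start by finding a point with no, or few, loops shorter than about $\log(2k-1)$. Our last result shows that Theorem A cannot be explained by an embedded ball.

**Theorem D.** *There is a constant $R$ such that, for every $k$, some closed orientable hyperbolic 3-manifold with $k$-free fundamental group contains no embedded ball of radius $R$.*

## 2. A volume inequality for groups acting on trees

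The following lemma integrates the Euler characteristic of a forest. Counts of this kind are familiar from the theory of cost; compare [LPV].

**Lemma 1.** *Let $G<\operatorname{Isom}\mathbb H^n$ be discrete and torsion-free. Suppose $G$ acts on a tree with finite quotient and trivial edge stabilizers. Assign measurable sets $U_v,U_e\subset\mathbb H^n$ equivariantly to the vertices and edges, with $U_e\subset U_v$ whenever $v$ is an endpoint of $e$. Assume each $\operatorname{vol}(U_v/G_v)$ is finite, and put $U=\bigcup_vU_v$. Then, summing over orbits,*
$$\operatorname{vol}(U/G)\le\sum_{[v]}\operatorname{vol}(U_v/G_v)-\sum_{[e]}\operatorname{vol}U_e .$$

*Proof.* For $z\in\mathbb H^n$, the vertices and edges whose sets contain $z$ form a forest. Let $\nu(z)$ and $\epsilon(z)$ be its numbers of vertices and edges. The integrals of $\nu$ and $\epsilon$ over a fundamental domain for $G$ are the two sums. In particular the forest is finite for almost every $z$. A finite nonempty forest has more vertices than edges, so $\nu-\epsilon\ge1_U$ almost everywhere. Now integrate. ∎

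Fix $o\in\mathbb H^n$. Write $q=q_n$ and $V=V_n$, and let $B_R$ be the ball of radius $R$ about $o$.

For a closed convex set $D\ni o$, let $\phi_D(t)$ be the proportion of the sphere $\partial B_t$ that lies in $D$. This function is nonincreasing, so
$$\operatorname{vol}(D\cap B_R)=\int_0^R\phi_D\,dV,\qquad \lim_{R\to\infty}\frac{\operatorname{vol}(D\cap B_R)}{V(R)}=\phi_D(\infty).\tag{1}$$

Consider a hyperplane at distance $t$ from $o$. A ray from $o$ crosses it exactly when its angle $\theta$ with the perpendicular satisfies $\cos\theta>\tanh t$. The substitution $\cos\theta=\tanh s$ shows that these rays have proportion $q(t)/2$. If $d(o,o')=2t$, the bisector of $o$ and $o'$ cuts $B_R\cap B(o',R)$ into two congruent caps. Hence
$$\lim_{R\to\infty}\frac{\operatorname{vol}(B_R\cap B(o',R))}{V(R)}=q(t).\tag{2}$$

For a discrete torsion-free group $H$, let $D_H$ be its Dirichlet domain centered at $o$, and put
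$$\Phi(H)=\phi_{D_H}(\infty)\in[0,1].$$
The trivial group has $\Phi=1$, and $\Phi$ does not increase when the group grows.

**Proposition 2.** *If $G=H*\langle g\rangle$ is discrete and torsion-free, with $g\neq1$, then*
$$\Phi(H)-\Phi(G)\ge q\big(\tfrac12d(o,go)\big).$$

*Proof.* Use the Bass–Serre tree whose vertices are the cosets $\gamma H$, and in which the edge $\gamma\in G$ joins $\gamma H$ to $\gamma gH$. Put $U_{\gamma H}=\gamma HB_R$ and $U_\gamma=\gamma(B_R\cap gB_R)$. Lemma 1 gives
$$\operatorname{vol}(D_G\cap B_R)\le\operatorname{vol}(D_H\cap B_R)-\operatorname{vol}(B_R\cap gB_R).$$
Divide by $V(R)$ and apply (1) and (2). ∎

**Proof of Theorem C.** Apply Proposition 2 along the chain $\langle g_1,\dots,g_i\rangle$ and add the inequalities.

For sharpness, Vitali's covering theorem gives finitely many disjoint closed round caps in $S^{n-1}$, arranged in antipodal pairs, of total proportion at least $1-\varepsilon$. Regard $S^{n-1}$ as the sphere at infinity seen from $o$. Pair the hyperplanes spanning antipodal caps by translations whose axes pass through $o$. These translations freely generate a Schottky group, and their sum in Theorem C is the total proportion of the caps. ∎

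**Lemma 3.** *If $\gamma_1,\gamma_2$ freely generate a discrete subgroup of $\operatorname{Isom}\mathbb H^3$, then for all $z_1,z_2\in\mathbb H^3$,*
$$\max\{d(z_1,\gamma_1z_1),\ d(z_2,\gamma_2z_2),\ d(z_1,z_2)\}\ge\log2 .$$

*Proof.* Take the graph consisting of two loops joined by an edge. The group acts freely on its universal cover. Assign the $R$-balls about the translates of $z_1$ and $z_2$ to the two orbits of vertices. To each edge assign the intersection of the balls at its ends.

By Lemma 1 and (2), the three listed distances $d_j$ satisfy $\sum_jq_3(d_j/2)\le2$. Since $q_3(\frac12\log2)=\frac23$, one of them is at least $\log 2$. ∎

## 3. Proof of Theorem A

Write $M=\mathbb H^n/\Gamma$. We may assume the volume is finite. Then $\Gamma$ is finitely generated. It is not free, since either $M$ is closed and aspherical or $\Gamma$ contains $\mathbb Z^2$. Hence $\operatorname{rank}\Gamma>k$.

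Construct a short basis as in Gromov [Gr]. Put $H_0=1$. Let $g_i$ minimize $d(o,go)$ over $g\in\Gamma\setminus H_{i-1}$, and put
$$H_i=\langle H_{i-1},g_i\rangle,\qquad t_i=\tfrac12d(o,g_io).$$
The $t_i$ are nondecreasing, and the chain reaches $\Gamma$ in finitely many steps.

**Step 1: at least $k$ steps are free products.** This is the rank-increment argument of [GS2, §2]. Each step raises the rank by at most one. For $1\le j\le k$, let $i$ be the first index with $\operatorname{rank}H_i\ge j$. Then $H_{i-1}$ and $H_i$ are free, of ranks $j-1$ and $j$. A basis of $H_{i-1}$ together with $g_i$ generates $H_i$ and has $j$ elements, so it is a basis. Thus $H_i=H_{i-1}*\langle g_i\rangle$. Let $J$ be the set of these $k$ indices.

**Step 2: the volume estimate.** Proposition 2 and the monotonicity of $\Phi$ give
$$\Phi(H_{i-1})\ge\sum_{j\in J,\ j\ge i}q(t_j).\tag{3}$$
In particular $\sum_{j\in J}q(t_j)\le1$.

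Every element outside $H_{i-1}$ moves $o$ by at least $2t_i$. So $D_\Gamma$ and $D_{H_{i-1}}$ agree inside $B_{t_i}$, and $\phi_{D_\Gamma}(t)\ge\Phi(H_{i-1})$ for $t<t_i$. Taking the least $i$ with $t_i>t$ in (3) gives
$$\phi_{D_\Gamma}(t)\ge\sum_{j\in J,\ t_j>t}q(t_j).$$
Integrating against $dV$ yields
$$\operatorname{vol}M\ge\sum_{j\in J}q(t_j)V(t_j).\tag{4}$$

**Step 3: convexity.** Define $F$ on $(0,1]$ by $F(q(t))=q(t)V(t)$. Write $V'(t)=\sigma\sinh^{n-1}t$ and $I(t)=\int_t^\infty\cosh^{1-n}s\,ds$. Then
$$F'(q(t))=V(t)-\sigma(\sinh t\cosh t)^{n-1}I(t).$$
This vanishes at $t=0$, and its derivative in $t$ is
$$\sigma\sinh^{n-1}t\,\Big[2-(\coth t+\tanh t)\,(n-1)\cosh^{n-1}t\;I(t)\Big].$$
The bracket is nonpositive, because $\coth t+\tanh t\ge2$ and
$$(n-1)I(t)\ge\int_t^\infty(n-1)\tanh s\,\cosh^{1-n}s\,ds=\cosh^{1-n}t .$$
Since $q$ is decreasing, $F$ is nonincreasing and convex. By (4) and Jensen's inequality,
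$$\operatorname{vol}M\ge kF\Big(\frac1k\sum_{j\in J}q(t_j)\Big)\ge kF(1/k)=V(r_{n,k}).$$
The formula for $n=3$ follows from $V_3(r)=\pi(\sinh2r-2r)$. ∎

In dimension 3, $q(t)V(t)\to\pi$ as $t\to\infty$. The same constant occurs in Agol's bound for the cusp volume of a free bicuspid group [Ag1, Lemma 3.1].

**Proof of the Corollary.** We use two known results.

* If $k\ge3$ and $\dim H_1(M;\mathbb F_2)\ge\max(3k-4,6)$, then $\pi_1M$ is $k$-free or $M$ contains an incompressible surface of genus $g\le k-1$ [CS2, Proposition 8.1].
* If $M$ contains an incompressible surface of genus $g$ and has Heegaard genus greater than $2g+1$, then $\operatorname{vol}M>6.45$ [GS2, §13].

Suppose $\dim H_1(M;\mathbb F_2)\ge3k-4$ with $k=4$ or $5$. The Heegaard genus is then greater than $2k-1$. So either $\operatorname{vol}M>6.45$, or $\pi_1M$ is $k$-free and Theorem A applies. ∎

## 4. Proof of Theorem B

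Without $k$-freeness, few steps of a short basis need be free products. We show instead that each long step accounts for its own embedded ball of radius $\delta/2$, where
$$\delta=0.69<\log2 .$$
The natural center for this ball is the midpoint of the corresponding loop. Most of the work concerns midpoints that lie in the thin part.

Throughout this section, $\Gamma<\operatorname{Isom}_+\mathbb H^3$ is a torsion-free lattice.

### 4.1 Thin parts

Call $\Gamma$ *separated* if, for all noncommuting $\gamma_1,\gamma_2\in\Gamma$ and all $z_1,z_2$, the maximum in Lemma 3 exceeds $\delta$.

**Lemma 4.** *If no two-generator subgroup of $\Gamma$ has finite index, then $\Gamma$ is separated. There is also a constant $V_0$ such that $\Gamma$ is separated whenever its covolume exceeds $V_0$.*

*Proof.* A torsion-free two-generator Kleinian group is free, abelian, or of finite covolume [JS, Theorem VI.4.1]. So the first assertion follows from Lemma 3.

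The second is a compactness argument; compare [Sh]. Suppose there are non-separated lattices with covolumes tending to infinity, and choose witnesses $\gamma_1,\gamma_2,z_1,z_2$ in each. Both $\gamma_i$ move $z_1$ by at most $3\delta$.

Let $\mu$ be a Margulis constant. Components of the $\mu$-thin part of $\mathbb H^3$ have abelian stabilizers, so some $\mu$-thick point $y$ lies within $3\delta$ of $z_1$. Take $y$ as base point and pass to a subsequence. The lattices converge geometrically to a discrete torsion-free group $\Gamma_\infty$, and the witnesses converge too.

The commutators $[\gamma_1,\gamma_2]$ move $y$ by at least $\mu$, so the limiting elements do not commute. By Lemma 3, they do not generate a free group. Hence $\Gamma_\infty$ has finite covolume. But manifolds converging geometrically to a finite-volume hyperbolic 3-manifold have bounded volume [Th, Chapters 5–6]. This is a contradiction. ∎

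Assume from now on that $\Gamma$ is separated. For a maximal abelian subgroup $C$, let
$$T_C=\{z: d(z,cz)<\delta\text{ for some }c\in C\setminus\{1\}\}.$$
If nonempty, this set has stabilizer $C$. It is an open *tube* about a geodesic when $C\cong\mathbb Z$, and an open *horoball* when $C\cong\mathbb Z^2$. Distinct sets $T_C$ are at distance at least $\delta$.

Call a point *thick* if it lies in no $T_C$. Boundary points of tubes are thick. Fix a base point $o$ that lies in no tube.

### 4.2 A modified short basis

We construct a chain $1=H_0<H_1<\dots<H_N=\Gamma$ with $H_i=\langle H_{i-1},x_i\rangle$. For orbit points, write $\gamma o\sim_i\gamma'o$ if $\gamma^{-1}\gamma'\in H_i$. These equivalence relations are $\Gamma$-invariant.

Given $H_{i-1}\ne\Gamma$, let $g_i$ minimize $d(o,go)$ over $g\notin H_{i-1}$, and put $t_i=\frac12d(o,g_io)$. An *edge of index $i$* is a $\Gamma$-translate of the segment $[o,g_io]$.

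Such an edge $[a,a']$ is *closing* if its midpoint lies in a tube $T_C$ and $a'\sim_{i-1}ca$ for some $c\in C$. This condition is symmetric in $a,a'$ and depends only on $i$. For a closing index $i$, let $T_i$ be the tube containing the midpoint of $[o,g_io]$, and let $C_i$ be its stabilizer. Then $g_i\in C_iH_{i-1}$.

Choose $x_i$ as follows.

* If $i$ is not closing, put $x_i=g_i$.
* If $i$ is closing, let $h\le i$ be the first closing index for which $T_h$ is a translate of $T_i$. If $h=i$, let $x_i$ generate $C_i$. If $h<i$, choose $x_i$ with $x_iT_h=T_i$.

In the closing case $C_i\le H_i$. So $g_i\in H_i$ in every case. The $g_i$ are therefore distinct, and their displacements are bounded because $\Gamma$ is finitely generated. Thus the process ends, and $\operatorname{rank}\Gamma\le N$.

The $t_i$ are nondecreasing, and the following hold.

**(P1)** The endpoints of an edge of index $i$ are equivalent under $\sim_i$ but not under $\sim_{i-1}$. Orbit points at distance less than $2t_i$ are equivalent under $\sim_{i-1}$.

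**(P2)** If $[a,a']$ is an edge with midpoint $m$, then $a$ is a nearest orbit point to every point of $[a,m]$.

**(P3)** If two closing edges of indices at most $l$ have midpoints in the same tube, then all their endpoints are equivalent under $\sim_l$.

Property (P1) is immediate. For (P2), it suffices to treat the point $m$. An orbit point closer than $t_i$ to $m$ would be at distance less than $2t_i$ from both endpoints, contradicting (P1).

For (P3), write the edges as $\gamma[o,g_io]$ and $\gamma'[o,g_jo]$. Their common tube equals both $\gamma yT_h$ and $\gamma'y'T_h$, where $y\in\{1,x_i\}$ and $y'\in\{1,x_j\}$. Thus $\gamma^{-1}\gamma'\in yC_h(y')^{-1}\subset H_l$.

### 4.3 Distances between edges

Call an index $i$ *long* if $2t_i\ge\log13$, that is, if $\tanh t_i\ge6/7$. We use two facts from hyperbolic trigonometry.

* **Comparison.** For $z\in[x,y]$, the number $\cosh d(w,z)$ is a nonnegative linear combination of $\cosh d(w,x)$ and $\cosh d(w,y)$. The coefficients depend only on $d(x,z)$ and $d(z,y)$. So increasing the distances from $w$ to the endpoints increases its distance to every point of the segment.
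* **Base angles.** An isosceles triangle with base $b$ and legs $\ell$ has base angle $\beta$ given by $\cos\beta=\tanh(b/2)/\tanh\ell$.

**Lemma 5.** *At most 59 indices are not long.*

*Proof.* Let $i<j$ be two such indices. By (P1), $d(g_io,g_jo)\ge2t_j$. So the angle $\theta$ at $o$ between $g_io$ and $g_jo$ satisfies
$$\cos\theta\le\frac{\tanh t_i}{\tanh2t_j}\le\frac{1+\tanh^2t_j}2<\frac{85}{98}.$$
The spherical caps of angular radius $\arccos(\sqrt{183}/14)$ about these directions are therefore disjoint. Each occupies a proportion $\frac12(1-\sqrt{183}/14)>1/60$ of the sphere. ∎

Define $\delta_1$ by $\cosh\delta_1=1.298$. Then $\delta_1>\log2>\delta$.

**Lemma 6.** *Let $e=[a,a']$ be an edge of long index $i$, with midpoint $m$. Let $e'=[b,b']$ be an edge of index $j\ne i$, with midpoint $m'$.*

(a) *We have $d(m,e')\ge\delta_1$.*

(b) *If $d([a,m],[b,m'])<\delta$, then $a\sim_{i-1}b$.*

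*Proof.* (a) Form a model isosceles triangle with base $2\min(t_i,t_j)$ and legs $2\max(t_i,t_j)$. Its base models the edge of smaller index, and one leg models the edge of larger index. Bars denote model objects.

Suppose $j>i$. Then $a\sim_{j-1}a'$, so one endpoint of $e'$ is inequivalent to both. By (P1), that endpoint is at distance at least $2t_j$ from $a$ and $a'$. By comparison, its distance to $m$ is at least the distance from the model apex to $\bar m$. The other endpoint of $e'$ is at distance at least $t_i$ from $m$, by (P2). A second comparison gives
$$d(m,w)\ge d(\bar m,\bar w)\qquad\text{for every }w\in e'.\tag{5}$$

Suppose $j<i$. The proof of (5) did not use longness, so with the roles exchanged it gives $d(m,m')\ge d(\bar m,\bar m')$. Also $d(m,b),d(m,b')\ge t_i$ by (P2). So the distance from $m$ to either half of $e'$ is at least the distance from $\bar m$ to the half of the base adjacent to $\bar e$.

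In both cases, $d(m,e')$ is at least the distance from $\bar m$ to the line containing $\bar e'$. Put $\tau=\tanh t_i$. The base angle satisfies $\cos\beta\le\tanh t_i/\tanh2t_i=(1+\tau^2)/2$. Hence
$$\sinh^2d(m,e')\ge\sinh^2t_i\,\sin^2\beta\ge\frac{\tau^2(3+\tau^2)}4\ge\frac{1647}{2401}>1.298^2-1 .$$

(b) Choose $w\in[b,m']$ with $d(w,[a,m])<\delta$. Suppose $d(w,a)\ge t_i$. Using (a), compare with the isosceles triangle with legs $t_i$ and base $\delta_1$. This gives
$$\sinh^2d(w,[a,m])\ge\sinh^2\delta_1\left(1-\frac{\tanh^2(\delta_1/2)}{\tau^2}\right)\ge(1.298^2-1)\left(1-\frac{49}{36}\cdot\frac{0.298}{2.298}\right)>0.563 .$$
But $\sinh^2\delta<\sinh^2(\log2)=0.5625$, a contradiction.

So $d(w,a)<t_i$. By (P2), $d(w,b)\le d(w,a)$. Therefore $d(a,b)<2t_i$, and (P1) applies. ∎

### 4.4 One ball for each step

Call an index *good* if it is long and the midpoints of its edges lie in no horoball $T_C$.

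**Proposition 7.** *The number of good indices is at most $4.47\operatorname{vol}(\mathbb H^3/\Gamma)$.*

*Proof.* We choose one thick point of $\mathbb H^3/\Gamma$ on the image of each good edge, so that the chosen points are at least $\delta$ apart.

If the midpoint is thick, choose it. By Lemma 6(a), it is at distance more than $\delta$ from every edge of another index. It remains to treat good indices whose midpoints lie in tubes.

**Marks.** Let $[a,a']$ be such an edge, with midpoint $m$ in a tube $T$. Each of its halves meets $\partial T$. On the half $[a,m]$, take the intersection point nearest $m$. Call it a *mark* with *root* $a$, and regard it as labelled by its half-edge.

In the quotient, each of these indices has two marks, which we denote $v$ and $v^*$. Write $v\mid w$, and say that $v$ and $w$ *conflict*, if they have different indices and are at distance less than $\delta$.

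Given a lift of one mark in a conflict, we may lift the other to lie at distance less than $\delta$ from it. These lifts have two properties:

* They lie on the boundary of the same tube, since $\Gamma$ is separated.
* If either has index $i$, their roots are equivalent under $\sim_{i-1}$, by Lemma 6(b).

We show by induction on the index that one mark of each index can be chosen without conflicts. The method is the propagation procedure used for 2-satisfiability.

**Propagation.** Suppose a conflict-free choice has been made for the indices below $j$. Let $w_0$ be a mark of index $j$, and start with $S=\{w_0\}$. Whenever some $w\in S$ conflicts with a previously chosen mark $v$ whose index is not yet represented in $S$, add $v^*$ to $S$ and call $w$ its parent.

When this process stops, $S$ is a tree descending from $w_0$, and its marks have distinct indices. If no two marks of $S$ conflict, use them for their indices and keep all other choices. This completes the inductive step. Otherwise, say that $w_0$ *fails*.

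**Claim.** *Suppose $w_0$ fails, and lift it to a mark on $\partial T$ with root $a_0$. Then there is a closing edge of index less than $j$, with midpoint in $T$, whose endpoints are equivalent to $a_0$ under $\sim_{j-1}$.*

Take two conflicting marks in $S$, and let $u$ be their last common ancestor. Descend from $u$ to one of them, cross the conflict, and ascend from the other back to $u$. This gives a closed chain
$$u\mid v_1,\ v_1^*\mid v_2,\ \dots,\ v_s^*\mid u\qquad(s\ge1),$$
in which $v_1,\dots,v_s$ have distinct indices, all less than $j$.

Lift the path in $S$ from $w_0$ to $u$, and then lift this chain, always lifting $v$ and $v^*$ to the same edge. All the lifted marks lie on $\partial T$, and all their roots are equivalent to $a_0$ under $\sim_{j-1}$. The first and last lifts of $u$ differ by an element $c$ of the stabilizer of $T$. Call their roots $b$ and $cb$.

Let $i$ be the largest index among $v_1,\dots,v_s$, and let $[a,a']$ be the corresponding lifted edge, in the direction traversed. The other edges of the closed chain have index less than $i$. Every conflict in it involves a mark of index at most $i$. Therefore
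$$b\sim_{i-1}a\qquad\text{and}\qquad a'\sim_{i-1}cb .$$
It follows that $a'\sim_{i-1}ca$, so $[a,a']$ is closing. This proves the claim.

Suppose both marks of index $j$ fail. Apply the claim to their lifts on a single edge. By (P3), the endpoints of that edge are equivalent under $\sim_{j-1}$, contradicting (P1). So one of the two marks does not fail, and the induction is complete.

**Packing.** The chosen points are centers of disjoint embedded open balls of radius $R=\delta/2=0.345$. We have $V_3(R)>0.1761$. By Böröczky's theorem [Bö], each ball occupies at most a proportion $d_3(R)$ of its Voronoi cell, where (see [GS2, §8])
$$d_3(R)=\frac{(3\beta-\pi)(\sinh2R-2R)}{3\int_\beta^{\operatorname{arcsec}3}\operatorname{arcsech}(\sec x-2)\,dx},\qquad \beta=\operatorname{arcsec}(2+\operatorname{sech}2R).$$
Here $d_3(0.345)=0.785\ldots<0.787$. Since $0.787/0.1761<4.47$, the proposition follows. ∎

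### 4.5 Completion of the proof

Let $M=\mathbb H^3/\Gamma$ be closed, and put $v=\operatorname{vol}M$. Then $v>0.94$ [GMM]. If $\Gamma$ is separated, every long index is good. Lemma 5 and Proposition 7 then give
$$\operatorname{rank}\Gamma\le4.47v+59.\tag{6}$$

**Part 2.** By Lemma 4, inequality (6) holds when $v>V_0$. Manifolds of volume at most $V_0$ have bounded rank, by the Margulis lemma.

**Part 1.** A finite-index subgroup of $\Gamma$ is not free. So if $\Gamma$ is 2-free, it has no two-generator subgroup of finite index, and (6) holds by Lemma 4.

For the bound $15v$ we drill out a geodesic. The manifold Vol3 has rank two, so it is not $M$. By Gabai–Trnkova [GT], $M$ therefore contains a closed geodesic, of some length $l$, with an embedded tube of radius $R=\frac12\log3$. The complement of this geodesic carries a complete one-cusped hyperbolic metric $M'=\mathbb H^3/\Gamma'$. The Agol–Dunfield inequality [AST, Theorem 10.1] gives
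$$\operatorname{vol}M'\le\coth^3(2R)\left(v+\frac{\pi l\sinh^2R}{\cosh2R}\right)\le\Big(\frac54\Big)^3\cdot\frac85\,v=\frac{25}8v,$$
because the tube has volume $\pi l\sinh^2R\le v$.

The group $\Gamma'$ surjects onto $\Gamma$, so it also has no two-generator subgroup of finite index. Hence it is separated. Let $P\cong\mathbb Z^2$ be a cusp group of $\Gamma'$, and normalize the upper half-space so that $T_P$ is the region above height 1. Run §4.2 for $\Gamma'$, with $o$ at a large height $h$.

Elements outside $P$ move $o$ by at least $2\log h$. So for large $h$, the elements $g_1,g_2$ form a reduced basis of the lattice $P$, we have $H_2=P$, and every index $i\ge3$ is long.

These indices are also good. A point at height $y>1$ lies within $|\log(h/y)|+O(1/h)$ of $Po$, uniformly in the point. Its distance from every other orbit point is at least $\log y+\delta+\log h$. So for large $h$, all its nearest orbit points lie in $Po$. By (P2) and (P1), it is not the midpoint of an edge of index at least 3.

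The image of $P$ in $\Gamma$ is cyclic. Thus Proposition 7 gives
$$\operatorname{rank}\Gamma\le1+(N-2)\le1+4.47\cdot\tfrac{25}8v<1+14v .$$
If $v\ge1$, this is at most $15v$. If $v<1$, the rank is at most $14<15v$.

**Part 3.** Let $r=\dim H_1(M;\mathbb F_p)$. If $r\le3$, the bounds follow from $v>0.94$. If $r\ge4$, then $\Gamma$ is 2-free [SW, Corollary 1.9], and part 1 applies.

A noncompact manifold of volume $v$ has fewer than $v$ cusps [Ad]. It has a closed hyperbolic Dehn filling of smaller volume [Th]. Filling a cusp lowers $r$ by at most one, so both coefficients increase by at most 1. ∎

## 5. Proof of Theorem D

Fix a closed orientable hyperbolic 3-manifold $M_0=\mathbb H^3/\Gamma$. Let $g$ generate a maximal cyclic subgroup, and let $l$ be its translation length.

The group $\Gamma$ is hyperbolic and virtually special [Ag2], and $\langle g\rangle$ is malnormal and quasiconvex. For sufficiently divisible $m$, the normal closure $L$ of $g^m$ has two properties:

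* $L$ is free, by Delzant [De].
* $Q=\Gamma/L$ is hyperbolic and virtually special, by Wise's Malnormal Special Quotient Theorem [Wi].

Fix such an $m$. The group $Q$ is not virtually cyclic, since otherwise a finite-index subgroup of $\Gamma$ would have cohomological dimension at most 2. Being hyperbolic, $Q$ is therefore not virtually abelian. It virtually embeds in a right-angled Artin group. So it is residually finite, and it has a finite-index subgroup mapping onto a free group of rank two [AM].

Now fix $k$. There are only finitely many conjugacy classes of closed orientable surface subgroups of $\Gamma$ with genus between $2$ and $k$ [Th, Corollary 8.8.6]. None lies in the free group $L$. Hence there is a finite-index normal subgroup $\Gamma_k\supset L$ that contains none of them and has first Betti number greater than $k$.

We check that $\Gamma_k$ is $k$-free. If it is not, Grushko's theorem gives a noncyclic, freely indecomposable subgroup of rank at most $k$. This subgroup has infinite index, by the Betti number condition. A compact core of the corresponding cover has nonempty incompressible boundary. By duality, the boundary has total genus at most $k$. This produces an excluded surface subgroup.

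Finally, $\Gamma_k$ contains every $\Gamma$-conjugate of $g^m$, and every point of $\mathbb H^3$ lies within $\operatorname{diam}M_0$ of the axis of such a conjugate. So the injectivity radius of $\mathbb H^3/\Gamma_k$ is everywhere at most $ml/2+\operatorname{diam}M_0$, independently of $k$. ∎
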